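\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amssymb,cite}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bH}{\boldsymbol{H}}
\newcommand{\bV}{\boldsymbol{V}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\artanh}{artanh}

\title{A maximum principle for Cahn--Hilliard systems\\
with regular and singular potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cahn--Hilliard equation does not preserve pointwise bounds. We prove, in
space dimension at most three, that it preserves them up to a constant which
depends neither on time nor on the ratio between the size of the domain and the
width of the interfaces. For the quartic potential, in the whole space or under
periodic conditions, the estimate is
$\|u(t)\|_\infty\le C\max\{1,\|u_0\|_\infty\}$ with an absolute constant $C$.
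Uniform bounds are also proved under Neumann and dynamic boundary conditions,
for potentials of any polynomial growth and for strongly singular potentials.
For the logarithmic potential we obtain uniform separation of local averages at
every temperature. For shallow quenches and data of small amplitude, we obtain
strict separation at all times in arbitrarily large three-dimensional domains.
The proof is a De Giorgi iteration across length scales for the $H^{-1}$
distance from a convex set.

\vspace{2mm}
\noindent\textbf{Key words:} Cahn--Hilliard system, maximum principle, uniform
bounds, separation property, dynamic boundary condition.

\vspace{2mm}
\noindent\textbf{AMS (MOS) subject classification:} 35B45, 35B50, 35K25, 35K61,
80A22.
\end{abstract}

\section{Introduction}

The Cahn--Hilliard equation \cite{CH58} models the demixing of a binary alloy.
Its unknown is a concentration, so it ought to stay in a fixed bounded range.
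For second order models this follows from the maximum principle, but a fourth
order equation has no such principle, and the standard estimates come from the
free energy instead. The energy grows with the volume of the sample. It
therefore does not exclude that, in a large sample and over a long time,
arbitrarily high concentrations build up somewhere. The purpose of this paper is
to show that this does not happen.

Let $\Omega_0\subset\R^d$, $d=2$ or $3$, be a bounded, connected and smooth
domain. For $R\ge1$ we put $\Omega:=R\,\Omega_0$ and $\Gamma:=\partial\Omega$,
and we consider
\begin{gather}
 \partial_tu-\Delta\mu=0,\quad \mu=-\Delta u+W'(u)
 \quad\mbox{in }\Omega\times(0,\infty),\label{bulk}\\
 \omega(\partial_tu-\Delta_\Gamma\mu)+\partial_\nu\mu=0,\quad
 \omega\mu=\partial_\nu u+\omega\bigl(-\Delta_\Gamma u+W'(u)\bigr)
 \quad\mbox{on }\Gamma\times(0,\infty),\label{bdry}\\
 u(0)=u_0.\label{init}
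\end{gather}
Here $u$ is the order parameter, $\mu$ the chemical potential, $\partial_\nu$
the outward normal derivative, $\Delta_\Gamma$ the Laplace--Beltrami operator,
and $\omega\in[0,1]$. We call this problem (P). For $\omega=1$ it is the system
of Goldstein, Miranville and Schimperna \cite{GMS11}, whose well-posedness for
general potentials was proved by Colli and Fukao \cite{CF15}. For $\omega=0$ it
is the Neumann problem. We also allow $\Omega_0=\R^d/\mathbb Z^d$, in which case
$\Gamma=\emptyset$. The main examples of nonlinearities are
\begin{equation}\label{examples}
 W'(r)=r^3-r,\qquad W'(r)=\artanh r-\kappa r,\qquad
 W'(r)=\frac{r}{(1-r^2)^l}-\kappa r .
\end{equation}
The second one comes from the logarithmic potential, and there $\kappa\ge1$ is
the critical temperature divided by the actual one. Shrinking $\Omega$ to
$\Omega_0$ turns \eqref{bulk} into
\begin{equation}\label{CHeps}
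 \partial_tu=\Delta\bigl(-\eps^2\Delta u+W'(u)\bigr)
\end{equation}
with $\eps=1/R$, and replaces $\omega$ by $\eps\omega$. Thus an estimate which
is uniform in $R$ is uniform in the width $\eps$ of the interfaces.

The closest earlier result is that of Caffarelli and Muler \cite{CM95}. They
proved an $L^\infty$ bound independent of $\eps$ in the whole space, when $W'$
is affine for large values of its argument. This excludes all of
\eqref{examples}. For this reason the quartic potential is often truncated in
numerical analysis \cite{SY10}; without truncation, the known bounds deteriorate
as $\eps\to0$, see, e.g., \cite{LQT16}. Pennant and Zelik \cite{PZ13}
constructed global solutions of infinite energy in $\R^3$ for polynomial and
strongly singular potentials, with bounds that grow in time. Bounds uniform in
time are available when the long waves are damped, by Dirichlet conditions in a
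cylinder \cite{EKZ14} or by the Oono term \cite{PZ13}. To our knowledge, the
uniform boundedness of solutions to the undamped quartic equation has remained
open. For the logarithmic potential, strict separation from $\pm1$ is known in
two dimensions, with constants depending on the domain, and for large times in
three dimensions; see \cite{MZ04,GGG23,Wu22}, and \cite{FW21,LW24} for dynamic
boundary conditions. Separation at all positive times in three dimensions is
known for modified models, see, e.g., \cite{CGGGR26}.

We prove the following, with constants independent of $R$, $\omega$ and time.
\begin{itemize}
\item Every sufficiently large interval is invariant for the averages of $u$ at
the scale $\ell$, up to an error $C\ell^{-1/4}$. The local energy is bounded.
This covers all of \eqref{examples}.
\item The function $W'(u)$ is bounded pointwise for potentials of polynomial
growth, and for the third example in \eqref{examples} with $l>5/3$.
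\item For the logarithmic potential with $\kappa$ close to $1$, data of small
amplitude give strictly separated solutions, also in three dimensions. The total
energy may be arbitrarily large, so spinodal decomposition and the subsequent
coarsening are included.
\end{itemize}
We do not solve the three-dimensional separation problem for the logarithmic
potential at arbitrary temperature and for arbitrary data. The double obstacle
potential is not treated, and we use the same potential in $\Omega$ and on
$\Gamma$.

The idea is to measure the violation of a bound $u\le k$ in $H^{-1}$. The
derivative of half the squared distance of $u$ from the set $\{v\le k\}$ equals
$-\int\chi\,(u-k)(\mu-W'(k))$, with $0\le\chi\le1$. No truncation of $u$ is
differentiated in this formula, and this is why the fourth order term does no
harm. The product $(u-k)(\mu-W'(k))$ turns out to be nonnegative up to an error
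controlled by the dissipation. On a parabolic cylinder of radius $L$, the
relative size of this error is $L^{-2}$. We can therefore descend from the scale
$R$ to the scale $1$, raising the level $k$ by summable amounts.

Several classical ideas enter. Invariance of convex sets is tested through the
distance function in \cite{Bre73}, and our identity is related to the $L^2$
duality estimate of \cite{PS00}. The condition on the level $k$ corresponds to
the invariant regions found in \cite{NP91} for a viscous diffusion equation.
Iteration down to a microscopic scale is familiar from homogenization
\cite{AL87}. The mean value of $\mu$ is estimated as in \cite{KNP95,MZ04}.
Weighted energy estimates and a growth condition like (A4) below are used in
\cite{PZ13}.

The paper is organized as follows.

Section 2 contains the weak formulation and the statements. In Section 3 we
prove a maximum principle in integral form on the whole domain. In Section 4 we
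localize it and iterate over the scales. Section 5 is concerned with pointwise
bounds. Three auxiliary lemmas are proved in Section 6. The contents are listed
below.
\begin{itemize}
\item[1.] Introduction
\item[2.] Main results
\begin{itemize}
\item[2.1.] Weak formulation
\item[2.2.] Assumptions and main theorems
\item[2.3.] Change of scale and conventions
\end{itemize}
\item[3.] Global estimate
\item[4.] Local estimates
\begin{itemize}
\item[4.1.] A priori estimates
\item[4.2.] The localized distance
\item[4.3.] Iteration over the scales
\end{itemize}
\item[5.] Pointwise bounds
\begin{itemize}
\item[5.1.] Regularity result
\item[5.2.] Quartic and logarithmic potentials
\end{itemize}
\item[6.] Appendix
\end{itemize}

\section{Main results}

\subsection{Weak formulation}

We endow $\overline\Omega$ with the measure $dm:=dx+\omega\,d\Gamma$. Space
integrals are taken with respect to $m$ unless another measure is shown, and
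$\|\cdot\|_s$ is the norm of $L^s(m)$, with $\|\cdot\|:=\|\cdot\|_2$. In these
integrals, $\nabla$ and $D^2$ mean the surface gradient and the surface Hessian
on $\Gamma$. For instance,
\[
 \int\nabla u\cdot\nabla z=\int_\Omega\nabla u\cdot\nabla z\,dx
 +\omega\int_\Gamma\nabla_\Gamma u\cdot\nabla_\Gamma z\,d\Gamma .
\]
Let $\bH:=L^2(m)$. Let $\bV$ be the space of $z\in H^1(\Omega)$ with trace in
$H^1(\Gamma)$, the last requirement being dropped if $\omega=0$. Its norm is
given by $\|z\|_{\bV}^2:=\|z\|^2+\|\nabla z\|^2$. The form above defines a
nonnegative self-adjoint operator $A$ in $\bH$. If $\omega>0$, then
\[
 Az=-\Delta z\ \mbox{ in }\Omega,\qquad
 Az=\omega^{-1}\partial_\nu z-\Delta_\Gamma z\ \mbox{ on }\Gamma,
\]
and $D(A)$ consists of the $z\in H^2(\Omega)$ with trace in $H^2(\Gamma)$, see
\cite[Lemma~C]{CF15}. If $\omega=0$, then $A$ is $-\Delta$ with the Neumann
condition.

\paragraph{Definition 2.1.}
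{\it A pair $(u,\mu)$ is a weak solution of {\rm (P)} if, for every $T>0$,
\begin{gather*}
 u\in H^1(0,T;\bV^*)\cap L^\infty(0,T;\bV)\cap L^2(0,T;D(A)),\\
 \mu\in L^2(0,T;\bV),\qquad W'(u)\in L^2(0,T;\bH),
\end{gather*}
if $u(0)=u_0$, and if $\partial_tu+A\mu=0$ in $\bV^*$ and $\mu=Au+W'(u)$ in
$\bH$ for a.a.\ $t>0$.}

\subsection{Assumptions and main theorems}

\begin{enumerate}
\item[(A1)] $W\in C^2(I)$ satisfies $W\ge0$ and $W''\ge-C_W$ for some $C_W\ge0$,
and one of the following holds.

\emph{Regular case:} $I=\R$ and
$c|r|^{p-1}-C\le W''(r)\le C(1+|r|^{p-1})$, with $p>1$ and $c,C>0$.

\emph{Singular case:} $I=(-1,1)$, $W'(r)\to\pm\infty$ as $r\to\pm1$, and $W''>0$
near $\pm1$.
\end{enumerate}
We call a level $k\in I$ \emph{admissible} if there is $c_0>0$ such that
\begin{equation}\label{adm}
 \bigl(W'(r)-W'(k)\bigr)(r-k)\ge c_0(r-k)^2\quad\mbox{for all }r\in I.
\end{equation}
This is an open condition, and $c_0$ can be chosen locally uniformly in $k$. By
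(A1), all levels close enough to the ends of $I$ are admissible. For
$W'(r)=r^3-r$ the condition reads $|k|>2/\sqrt3$. Our assumptions on the initial
datum are:
\begin{enumerate}
\item[(A2)] $u_0\in\bV$ and $k_-\le u_0\le k_+$, where $k_-<k_+$ are admissible;
\item[(A3)] $|\nabla u_0|\le M$ a.e.
\end{enumerate}
Under (A1) and (A2), problem (P) has a unique weak solution. For $\omega=1$ this
is \cite[Theorems~2.1 and~2.2]{CF15}, and the case $0<\omega<1$ reduces to it by
a dilation. The Neumann and periodic cases are classical, see, e.g.,
\cite{KNP95,Wu22}.

The first result bounds the total overshoot by the initial energy. We write
$e(u):=\frac12|\nabla u|^2+W(u)$.

\paragraph{Theorem 2.1.}
{\it Assume {\rm (A1)} and {\rm (A2)}. There is a constant $C$, depending only
on $W$ and $k_\pm$, such that}
\[
 \int_0^\infty\!\!\int\dist\bigl(u,[k_-,k_+]\bigr)^2\le C\int e(u_0).
\]

The second result is local. For $y\in\overline\Omega$ and $\ell>0$ we set
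\[
 B(y):=\{x\in\overline\Omega:|x-y|\le1\},\qquad
 \langle z\rangle_{y,\ell}:=\frac{\int e^{-|x-y|/\ell}z}{\int e^{-|x-y|/\ell}} .
\]
On the torus, $|x-y|$ denotes the distance between $x$ and $y$.

\paragraph{Theorem 2.2.}
{\it Assume {\rm (A1)--(A3)}. There is a constant $C$, depending only on
$\Omega_0$, $W$, $k_\pm$ and $M$, such that for all $R\ge1$, $\omega\in[0,1]$,
$y\in\overline\Omega$ and $t\ge0$}
\begin{gather}
 k_--C\ell^{-1/4}\le\langle u(t)\rangle_{y,\ell}\le k_++C\ell^{-1/4}
 \quad\mbox{\it whenever }1\le\ell\le R,\label{avg}\\
 \int_{B(y)}e\bigl(u(t)\bigr)
 +\int_t^{t+1}\!\!\int_{B(y)}\bigl(\mu^2+|\nabla\mu|^2\bigr)\le C.\label{ul}
\end{gather}

For pointwise bounds we add a growth condition:
\begin{enumerate}
\item[(A4)] $W''\le C(1+|W'|)^q$ in $I$, for some $q\in(1,8/5)$ and $C>0$.
\end{enumerate}
It always holds in the regular case. The third example in \eqref{examples}
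satisfies it if $l>5/3$.

\paragraph{Theorem 2.3.}
{\it Assume {\rm (A1)--(A4)} and let $t_0>0$. There is a constant $C$, depending
only on $\Omega_0$, $W$, $k_\pm$, $M$ and $t_0$, such that
\[
 \bigl\|W'\bigl(u(t)\bigr)\bigr\|_\infty\le C\quad\mbox{for all }t\ge t_0 .
\]
In particular, $u(t)$ takes values in a compact subset of $I$ which is
independent of $R$, $\omega$ and $t\ge t_0$. One may take $t_0=0$ if
$u_0\in D(A)$, $\mu_0:=Au_0+W'(u_0)\in\bV$ and $|\nabla\mu_0|\le M$.}
\vspace{3mm}

In the whole space no smoothness of the data is needed. There, a solution of
\eqref{CHeps} means a mild solution which is bounded on bounded time intervals.
Periodic problems, and Neumann problems in boxes, are particular cases.

\paragraph{Corollary 2.1.}
{\it There is an absolute constant $C_*$ with the following property. Let
$d\le3$, $\eps>0$, $W'(r)=r^3-r$ and $u_0\in L^\infty(\R^d)$. Then \eqref{CHeps}
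has a unique global solution, and}
\[
 \|u(t)\|_{L^\infty(\R^d)}\le C_*\max\bigl\{1,\|u_0\|_{L^\infty(\R^d)}\bigr\}
 \quad\mbox{\it for all }t\ge0 .
\]

\paragraph{Corollary 2.2.}
{\it Let $W'(r)=\artanh r-\kappa r$, where $1\le\kappa\le1+\delta^2$ and
$\delta>0$.
\begin{enumerate}
\item[\rm(i)] If $d\le3$, $\delta\le1/(2C_*)$ and $|u_0|\le\delta$ in $\R^d$,
then for every $\eps>0$ equation \eqref{CHeps} has a global solution with
$|u|\le C_*\delta\le1/2$.
\item[\rm(ii)] There is $\delta_*>0$, depending only on $\Omega_0$, such that
the solution of {\rm (P)} satisfies $|u|\le1/2$ for all times, provided that
$\delta\le\delta_*$, $R\ge1/\delta$, $u_0\in D(A)$, $\mu_0\in\bV$,
$|u_0|\le\delta$, $|\nabla u_0|\le\delta^2$ and $|\nabla\mu_0|\le\delta^4$.
\end{enumerate}}

\paragraph{Remark 1.} Necessarily $C_*>1$. Indeed, if a smooth datum with
$|u_0|\le k$ equals $k-|x|^4$ near the origin, then $\partial_tu(0,0)>0$.
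Corollary 2.1 shows that a truncation of the quartic potential beyond a fixed
level, independent of $\eps$, does not change the solution.

\subsection{Change of scale and conventions}

Let $1\le L\le R$. We say that we work \emph{at the scale $L$} when we use $x/L$
and $t/L^2$ as independent variables, without renaming anything. Then $R$ and
$\omega$ are replaced by $R/L\ge1$ and $\omega/L\le1$, and the system becomes
\begin{equation}\label{Peps}
 \partial_tu+A\mu=0,\qquad\mu=\eps^2Au+W'(u),\qquad\eps:=1/L .
\end{equation}
The energy density is $e:=\frac{\eps^2}2|\nabla u|^2+W(u)$. Under (A2) and (A3),
its initial value is bounded pointwise, uniformly in $L$.

We fix $\eta_0>0$ so that $[k_--2\eta_0,k_++2\eta_0]\subset I$ and \eqref{adm}
holds with one constant $c_0$ for all levels within distance $\eta_0$ of
$k_\pm$. Let $\Lambda\ge c_0$ be a bound for $W$, $|W'|$ and $|W''|$ on that
interval, and put $J:=[k_--\eta_0,k_++\eta_0]$. With
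$Q(r):=(1+|r|)(1+|W'(r)|)$, assumption (A1) gives
\begin{equation}\label{struct}
 r^2\le C\bigl(1+W(r)\bigr),\qquad W(r)\le CQ(r),\qquad
 W'(r)(r-\bar r)\ge c\,Q(r)-C
\end{equation}
for $r\in I$ and $\bar r\in J$. From now on, $c$ and $C$ denote positive
constants which may depend on $\Omega_0$, $k_\pm$, $M$, $\eta_0$, $c_0$,
$\Lambda$ and the constants in (A1), (A4) and \eqref{struct}. They never depend
on $R$, $\omega$, $L$, $y$ or $t$. We prove upper bounds only, since the lower
ones follow on replacing $(u,\mu,W(r))$ by $(-u,-\mu,W(-r))$. Positive and
negative parts are written $r^\pm$.

For $y\in\overline\Omega$ and $0<\theta\le1$, Lemma A provides a \emph{weight}
$\zeta=\zeta_{y,\theta}\in C^\infty(\overline\Omega)$ with
\begin{equation}\label{weight}
 c\le\zeta(x)e^{\theta|x-y|}\le C,\qquad
 |\nabla\zeta|+|D^2\zeta|\le C\theta\zeta,\qquad
 \partial_\nu\zeta=0\mbox{ on }\Gamma .
\end{equation}
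We write $\zeta_y:=\zeta_{y,1}$. By Lemma B, if $\zeta$ is a weight or
$\zeta=1$, then
\begin{align}
 \|\zeta z\|_6&\le C\bigl(\|\zeta\nabla z\|+\|\zeta z\|\bigr)
 &&\mbox{for }z\in\bV,\label{sob}\\
 \|\zeta D^2z\|+\|\zeta\nabla z\|_6
 &\le C\bigl(\|\zeta Az\|+\|\zeta\nabla z\|+\|\zeta z\|\bigr)
 &&\mbox{for }z\in D(A).\label{ell}
\end{align}
Moreover, there is $\sigma\in(0,1]$ such that
\begin{equation}\label{poin}
 \inf_{a\in\R}\int e^{-|x-y|}|z-a|^2\le C\int e^{-\sigma|x-y|}|\nabla z|^2
 \quad\mbox{for }z\in\bV .
\end{equation}
The constants in \eqref{weight}--\eqref{poin} depend only on $\Omega_0$. We
often use the following consequence of a covering by unit balls: for $g\ge0$ and
fixed $s>0$, the quantities $\sup_y\int_{B(y)}g$ and $\sup_y\int e^{-s|x-y|}g$
are comparable.

\section{Global estimate}

In this section we prove Theorem 2.1. We work at an arbitrary scale $L$. For a
level $k\in[k_+,k_++\eta_0]$ we put
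\[
 z:=u-k,\qquad w:=\mu-W'(k).
\]
If $\mu$ were equal to $W'(u)$, then $z$ and $w$ would have the same sign. The
first lemma says that the defect is controlled by the dissipation.

\paragraph{Lemma 3.1.}
{\it Let $\zeta=1$, or let $\zeta=\zeta_y$ and $\eps$ be small enough. For a.a.\
$t$ and every measurable function $\chi$ with $0\le\chi\le1$,}
\begin{equation}\label{sign}
 \int\chi\zeta^2zw\ge c\int\chi\zeta^2\Bigl(z^2+\frac{w^2}{1+|w|}\Bigr)
 -C\eps^2\int\zeta^2|\nabla\mu|^2 .
\end{equation}
{\it If $\zeta=1$, the constants depend only on $c_0$, $\Lambda$ and $\eta_0$.}

\paragraph{Proof.} Define a Lipschitz function $\gamma$ and two elements of
$\bV$ by
\[
 \gamma(s):=\begin{cases}s/c_0&\mbox{if }s\le0,\\
 \min\{s/(2\Lambda),\eta_0\}&\mbox{if }s\ge0,\end{cases}\qquad
 r_1:=\bigl(\gamma(w)-z\bigr)^+,\quad r_2:=\bigl(z+\gamma(-w)\bigr)^+ .
\]
We claim that
\begin{equation}\label{pointw}
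 \mu-W'(u)\ge c_0r_1+\tfrac12w^+\quad\mbox{where }r_1>0 .
\end{equation}
Write $\mu-W'(u)=w-h$, with $h:=W'(k+z)-W'(k)$. If $w\le0$, then $z<0$, and
\eqref{adm} gives $w-h\ge w-c_0z=c_0r_1$. If $w>0$, then
$w\ge\frac12w+\Lambda\gamma(w)$. In this case either $z\le0$ and $h\le c_0z$, or
$0<z<\eta_0$ and $h\le\Lambda z$. Both alternatives give \eqref{pointw}.

We test the second equation in \eqref{Peps} by $\zeta^2r_1$. Since
$\nabla u=\nabla\gamma(w)-\nabla r_1$ where $r_1>0$, the Young inequality yields
\begin{align*}
 \int\zeta^2\bigl(c_0r_1^2+\tfrac12r_1w^+\bigr)
 &\le\eps^2\int\bigl(\nabla\gamma(w)-\nabla r_1\bigr)\cdot
 \bigl(\zeta^2\nabla r_1+2\zeta r_1\nabla\zeta\bigr)\\
 &\le C\eps^2\int\zeta^2|\nabla\mu|^2+C\eps^2\int|\nabla\zeta|^2r_1^2 .
\end{align*}
The last term vanishes if $\zeta=1$, and otherwise it is absorbed. The argument
for $r_2$ is symmetric, so that
\begin{equation}\label{rest}
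 \int\zeta^2\bigl(r_1^2+r_2^2+r_1w^++r_2w^-\bigr)
 \le C\eps^2\int\zeta^2|\nabla\mu|^2 .
\end{equation}
The function $z^*:=z+r_1-r_2$ is the projection of $z$ onto the interval
$[\gamma(w),-\gamma(-w)]$. It has the sign of $w$, and
$\gamma(|w|)\le|z^*|\le|w|/c_0$. Therefore
\[
 z^*w\ge c\Bigl(|z^*|^2+\frac{w^2}{1+|w|}\Bigr),\quad
 zw\ge z^*w-r_1w^+-r_2w^-,\quad z^2\le2\bigl(|z^*|^2+r_1^2+r_2^2\bigr).
\]
We multiply by $\chi\zeta^2$, integrate, and use \eqref{rest}. \hfill$\Box$
\vspace{3mm}

For $g\in\bV^*$ and $0<\lambda\le1$, we now define
\begin{equation}\label{defF}
 F_\lambda(g):=\max_{\psi\in\bV,\ \psi\ge0}
 \Bigl\{\langle g,\psi\rangle-\frac12\int\bigl(|\nabla\psi|^2+\lambda\psi^2\bigr)\Bigr\},
 \qquad F:=F_1\le F_\lambda .
\end{equation}
This is half the squared distance of $g$ from the cone of nonpositive
functionals, in the corresponding dual norm. Hence $F_\lambda$ is of class $C^1$
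on $\bV^*$, its derivative is the maximizer $\psi$, and
$2F_\lambda(g)=\|\nabla\psi\|^2+\lambda\|\psi\|^2$. If $g\in\bH$, Lemma C shows
that $\psi\in D(A)$ and
\begin{equation}\label{obst}
 A\psi+\lambda\psi=\chi g,\qquad0\le\chi\le1,\qquad
 \chi=1\mbox{ on }\{\psi>0\}\cup\{g>0\}.
\end{equation}
From \eqref{defF} and \eqref{sob} we also have, for $g\in\bH$,
\begin{equation}\label{Fprop}
 F(g)\le C\|g^+\|_{6/5}^2,\qquad
 \int g\varphi\le\sqrt{2F(g)}\,\|\varphi\|_{\bV}\quad\mbox{if }0\le\varphi\in\bV .
\end{equation}

\paragraph{Proposition 3.1.}
{\it Assume {\rm (A1)} and {\rm (A2)}. At every scale, and with a constant
depending only on $W$ and $k_+$,}
\begin{equation}\label{global}
 \sup_{t\ge0}F\bigl(u(t)-k_+\bigr)+\int_0^\infty\bigl\|(u-k_+)^+\bigr\|^2dt
 \le C\eps^2\int e(0).
\end{equation}

\paragraph{Proof.} Take $k=k_+$, and let $\psi$ and $\chi$ correspond to
$g=z(t)$ in \eqref{obst}. For a.a.\ $t$,
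\[
 \frac d{dt}F_\lambda(z)=\langle\partial_tu,\psi\rangle=-\int wA\psi
 =-\int\chi zw+\lambda\int w\psi .
\]
Since $\lambda\|\psi\|^2\le2F_\lambda(z)$, Lemma 3.1 gives
\[
 \frac d{dt}F_\lambda(z)+c\|z^+\|^2
 \le C\eps^2\|\nabla\mu\|^2+\sqrt\lambda\bigl(F_\lambda(z)+\|w\|^2\bigr).
\]
We have $F_\lambda(z(0))=0$ by (A2). The energy identity, which is
\eqref{energy} below with $\zeta=1$, gives
$\int_0^\infty\|\nabla\mu\|^2dt\le\int e(0)$. We apply the Gronwall lemma on
$(0,T)$ and use $F\le F_\lambda$. Then we let $\lambda\to0$, and finally
$T\to\infty$. \hfill$\Box$
\vspace{3mm}

Theorem 2.1 follows from \eqref{global} with $L=1$ and from its counterpart for
$k_-$.

\section{Local estimates}

This section contains the proof of Theorem 2.2. We assume (A1)--(A3) and work at
a scale $L$.

\subsection{A priori estimates}

\paragraph{Lemma 4.1.}
{\it For every weight $\zeta$, for $s\in\{2,6\}$ and for a.a.\ $t$,}
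\begin{gather}
 \|\zeta W'(u)\|_s\le C\bigl(\|\zeta\mu\|_s+\|\zeta u\|_s
 +\eps^2\|\zeta\nabla u\|_s\bigr),\label{Wp}\\
 \eps^4\bigl(\|\zeta D^2u\|^2+\|\zeta\nabla u\|_6^2\bigr)
 \le C\int\zeta^2(1+e+\mu^2).\label{H2}
\end{gather}

\paragraph{Proof.} The function $\beta(r):=W'(r)+C_Wr$ is nondecreasing, and its
truncation $\beta_n$ at the values $\pm n$ is Lipschitz continuous. We test
$\eps^2Au+\beta(u)=\mu+C_Wu$ by $\zeta^s\beta_n(u)^{s-1}$ and drop the
nonnegative term containing $\beta_n'$. By the H\"older inequality,
$\|\zeta\beta_n(u)\|_s$ is bounded by the right-hand side of \eqref{Wp}. Letting
$n\to\infty$ proves \eqref{Wp}. The case $s=2$ and the equation bound
$\eps^2\|\zeta Au\|$. Then \eqref{H2} follows from \eqref{ell} and
\eqref{struct}. \hfill$\Box$
\vspace{3mm}

The next lemma shows that a bound on the averages of $u$ controls the local
energy for all times.

\paragraph{Lemma 4.2.}
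{\it Let $\eps$ be small enough, and suppose that
$\langle u(t)\rangle_{y,1}\in J$ for all $y$ and $t$. Then, for all $y$,}
\begin{gather}
 \int e^{-|x-y|}(e+\mu^2)\le C+C\int e^{-\sigma|x-y|}|\nabla\mu|^2
 \quad\mbox{\it for a.a.\ }t,\label{static}\\
 \int_{B(y)}e(t)+\int_t^{t+1}\!\!\int_{B(y)}\bigl(\mu^2+|\nabla\mu|^2\bigr)\le C
 \quad\mbox{\it for all }t\ge0 .\label{ulL}
\end{gather}

\paragraph{Proof.} Put $\rho:=e^{-|x-y|}$ and $\bar u:=\langle u\rangle_{y,1}$,
and note that $c\le\int\rho\le C$. Let
\[
 N^2:=\inf_{a\in\R}\int\rho|\mu-a|^2,\qquad U^2:=1+\int\rho u^2,\qquad
 P:=\int\rho\,Q(u).
\]
Then
\begin{equation}\label{UP}
 U^2\le CP,\qquad U\int\rho|W'(u)|\le CP .
\end{equation}
In the singular case this is clear, because $U\le C$. In the regular case it
follows from the H\"older inequality, because $1+|W'(r)|$ is comparable to
$(1+|r|)^p$.

We test the second equation in \eqref{Peps} by $\rho(u-\bar u)$, whose integral
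is zero. By \eqref{struct} and $|\nabla\rho|\le\rho$,
\[
 \frac{\eps^2}2\int\rho|\nabla u|^2+cP\le C+NU+\frac{\eps^2}2U^2 .
\]
For small $\eps$ the last term is absorbed, and
$\eps^2\int\rho|\nabla u|^2+P\le C(1+N)U$. Together with \eqref{UP} and
\eqref{struct}, this gives
\[
 U+\int\rho|W'(u)|\le C(1+N),\qquad\int\rho\,e\le C(1+N)^2 .
\]
Testing by $\rho$, we find $|\int\rho\mu|\le C(1+N)$, and hence
$\int\rho\mu^2\le C(1+N)^2$. Now \eqref{static} follows from \eqref{poin}.

Next, let $\zeta=\zeta_{y_0,\theta}$ with $\theta\le\sigma/4$. We multiply
\eqref{static} by $\zeta(y)^2$ and integrate over $y\in\Omega$. As
$\zeta(y)\le Ce^{\theta|x-y|}\zeta(x)$ for all $x$ and $y$, we obtain
\begin{equation}\label{static2}
 \int\zeta^2(e+\mu^2)\le C\int\zeta^2\bigl(1+|\nabla\mu|^2\bigr),
\end{equation}
with $C$ independent of $\theta$.

The first variation of $\int\zeta^2e$ at $u$ is
$\zeta^2\mu-\eps^2\nabla\zeta^2\cdot\nabla u$. This function belongs to
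$L^2(0,T;\bV)$: since $\partial_\nu\zeta=0$, the trace of its bulk part is its
surface part. After the addition of $\frac12C_W\|\zeta u\|^2$, the functional is
convex and coercive on $\bV$. The chain rule \cite[Lemme~3.3]{Bre73}, applied in
the Hilbert space $\bV^*$, shows that $\int\zeta^2e$ is absolutely continuous on
$[0,T]$ and that
\begin{equation}\label{energy}
 \frac d{dt}\int\zeta^2e
 =-\int\nabla\mu\cdot\nabla\bigl(\zeta^2\mu-\eps^2\nabla\zeta^2\cdot\nabla u\bigr).
\end{equation}
By \eqref{weight}, \eqref{H2} and \eqref{static2},
\begin{align*}
 \frac d{dt}\int\zeta^2e+\int\zeta^2|\nabla\mu|^2
 &\le C\theta\int\zeta^2|\nabla\mu|\bigl(|\mu|+\eps^2|D^2u|+\eps^2|\nabla u|\bigr)\\
 &\le C\theta\int\zeta^2\bigl(1+|\nabla\mu|^2\bigr).
\end{align*}
We fix $\theta$ so that $C\theta\le1/2$. Using \eqref{static2} once more, we
arrive at
\[
 \frac d{dt}\int\zeta^2e+c\int\zeta^2\bigl(e+\mu^2+|\nabla\mu|^2\bigr)\le C .
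\]
Since $e(0)\le C$ pointwise, \eqref{ulL} follows. \hfill$\Box$

\subsection{The localized distance}

We now prove a local version of Proposition 3.1 on short time intervals. Put
\[
 K:=2\log(1/\eps),\qquad\tau:=K^{-6}.
\]

\paragraph{Lemma 4.3.}
{\it Under the hypotheses of Lemma 4.2, let $k\in[k_+,k_++\eta_0]$, $z=u-k$ and
$\zeta=\zeta_y$. For every $t_1\ge0$,}
\begin{equation}\label{stab}
 \sup_{t_1\le t\le t_1+\tau}F\bigl(\zeta z(t)\bigr)
 +\int_{t_1}^{t_1+\tau}\|\zeta z^+\|^2dt\le CF\bigl(\zeta z(t_1)\bigr)+C\eps^2 .
\end{equation}

\paragraph{Proof.} Let $\psi$ and $\chi$ correspond to $g=\zeta z(t)$ and
$\lambda=1$ in \eqref{obst}. Write $F=F(\zeta z(t))$ and
$\Psi:=\psi+|\nabla\psi|$. The function $\Psi$ vanishes a.e.\ on $\{\psi=0\}$,
so $\Psi=\chi\Psi$. By \eqref{sob} and \eqref{ell},
\begin{equation}\label{Psi}
 \|\Psi\|^2\le CF,\qquad\|\Psi\|_6^2\le C\|A\psi+\psi\|^2\le C\int\chi\zeta^2z^2 .
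\end{equation}
Thanks to \eqref{weight}, we have $\zeta\psi\in D(A)$ and
\[
 A(\zeta\psi)=\chi\zeta^2z-\zeta\psi-2\nabla\zeta\cdot\nabla\psi+\psi A\zeta,
\]
where the last three terms are bounded by $C\zeta\Psi$. Since
$F'=\langle\partial_tu,\zeta\psi\rangle=-\int wA(\zeta\psi)$, Lemma 3.1 gives
\begin{equation}\label{diffF}
 F'+c\int\chi\zeta^2\Bigl(z^2+\frac{w^2}{1+|w|}\Bigr)
 \le C\eps^2\|\zeta\nabla\mu\|^2+C\int\chi\zeta|w|\Psi .
\end{equation}
Let $E:=\{x\in\overline\Omega:|x-y|\le K\}$. By the Young inequality, the last
term of \eqref{diffF} is at most
\[
 c\int\chi\zeta^2\frac{w^2}{1+|w|}+C\int_E(1+|w|)\Psi^2
 +\int_{\overline\Omega\setminus E}\zeta^2w^2+CF,
\]
with the constant $c$ of \eqref{diffF}. Put $b:=\|1+|w|\|_{L^6(E)}$. The
H\"older inequality and \eqref{Psi} yield
\[
 C\int_E(1+|w|)\Psi^2\le Cb\,\|\Psi\|^{3/2}\|\Psi\|_6^{1/2}
 \le\frac c2\int\chi\zeta^2z^2+Cb^{4/3}F .
\]
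Since $\chi=1$ where $z>0$, we conclude that
\[
 F'+\frac c2\|\zeta z^+\|^2\le C(1+b^{4/3})F+C\eps^2\|\zeta\nabla\mu\|^2
 +\int_{\overline\Omega\setminus E}\zeta^2w^2 .
\]
By \eqref{ulL}, the integral of the last two terms over $(t_1,t_1+1)$ is at most
$C\eps^2+Ce^{-K}\le C\eps^2$. The set $E$ is covered by $CK^3$ unit balls. Hence
\eqref{sob} and \eqref{ulL} give $\int_{t_1}^{t_1+1}b^2dt\le CK^3$, and
\[
 \int_{t_1}^{t_1+\tau}b^{4/3}dt\le\tau^{1/3}(CK^3)^{2/3}\le C .
\]
The Gronwall lemma now gives \eqref{stab}. \hfill$\Box$

\subsection{Iteration over the scales}

Let $J_L:=[k_--6L^{-1/4},\,k_++6L^{-1/4}]$. We call the scale $L$ \emph{good}
if, in the variables of that scale, we have for all $y$ and all $t\ge0$
\begin{gather}
 \int_t^{t+1}\!\!\int_{B(y)}\dist(u,J_L)^2\le\frac1L,\label{good1}\\
 \langle u(t)\rangle_{y,\ell}\in J_L\quad\mbox{for }\tfrac12\le\ell\le1 .\label{good2}
\end{gather}

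\paragraph{Lemma 4.4.}
{\it There is a constant $L_0\ge2$ with the following properties. If $R\ge L_0$,
then the scale $R$ is good. If $L_0\le L\le R$ and $L$ is good, then Lemma 4.2
applies at the scale $L$, and $L/2$ is good.}

\paragraph{Proof.} At the scale $R$ the domain is $\Omega_0$, so the right-hand
side of \eqref{global} is at most $C\eps^2$. For large $R$, this gives
\eqref{good1}, and it gives \eqref{good2} by \eqref{Fprop}.

Let $L\ge L_0$ be good. We work at the scale $L$ and put $\eta:=\eps^{1/4}$ and
$k:=k_++6\eta$. We take $L_0$ so large that $7\eta\le\eta_0$ and that $\eps$ is
as small as the previous lemmas require. By \eqref{good2}, Lemmas 4.2 and 4.3
apply.

Fix $y$ and $t\ge0$, and let $\zeta=\zeta_y$. If $t\le\tau/2$, we set $t_1:=0$;
then $u(t_1)\le k$. Otherwise, \eqref{good1} and a covering by unit balls
provide $t_1\in[t-\tau/2,t]$ such that
\[
 \int\zeta^{6/5}\bigl|(u(t_1)-k)^+\bigr|^2\le C\eps/\tau .
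\]
We have $(r-\eta)^+\le\eta^{-2/3}(r^+)^{5/3}$ for all $r\in\R$. Hence, in both
cases, \eqref{Fprop} implies
\[
 F\bigl(\zeta(u(t_1)-k-\eta)\bigr)\le C\eta^{-4/3}(\eps/\tau)^{5/3}
 =CK^{10}\eps^{4/3}.
\]
We apply Lemma 4.3 with the level $k+\eta=k_++7\eta$ and obtain
\begin{equation}\label{gain}
 F\bigl(\zeta(u(t)-k_+-7\eta)\bigr)
 +\int_t^{t+\tau/2}\bigl\|\zeta(u-k_+-7\eta)^+\bigr\|^2ds\le CK^{10}\eps^{4/3}.
\end{equation}
The upper end of $J_{L/2}$ is $k_++6\cdot2^{1/4}\eta>k_++7.1\,\eta$. We add
\eqref{gain} over at most $CK^6$ consecutive time intervals, do the same for the
lower level, and pass to the scale $L/2$. The left-hand side of \eqref{good1} at
that scale is then at most $CK^{16}\eps^{4/3}$. This is less than $2\eps$ if
$L_0$ is large.

Finally, let $\frac14\le\ell\le\frac12$. The function
$\varphi:=e^{-|x-y|/\ell}/\zeta$ is nonnegative, and $\|\varphi\|_{\bV}\le C$.
By \eqref{Fprop} and \eqref{gain},
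\[
 \langle u(t)\rangle_{y,\ell}\le k_++7\eta+CK^5\eps^{2/3}\le k_++7.1\,\eta
\]
if $L_0$ is large. With the corresponding lower bound, this is \eqref{good2} at
the scale $L/2$. None of the constants $C$ above depends on $L_0$. \hfill$\Box$

\paragraph{Proof of Theorem 2.2.} Let $R\ge L_0$. By Lemma 4.4, all the scales
$2^{-j}R\ge L_0$ are good. Thus \eqref{good2} gives \eqref{avg} for
$L_0\le\ell\le R$, with $C=6$. One of these scales lies in $[L_0,2L_0)$. We
apply Lemma 4.2 at that scale and return to the original variables. This proves
\eqref{ul}, and by \eqref{static} it also proves
\begin{equation}\label{mubound}
 \sup_y\int_{B(y)}\mu^2\le C+C\sup_y\int_{B(y)}|\nabla\mu|^2
 \quad\mbox{for a.a.\ }t .
\end{equation}
If $R<L_0$, we repeat the proof of Lemma 4.2 at the scale $1$, with
$\rho=\zeta=1$ and the usual Poincar\'e inequality. The mean value $\bar u$ is
then conserved and lies in $[k_-,k_+]$, and no smallness of $\eps$ is needed. So
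\eqref{ul} and \eqref{mubound} hold in this case as well. Finally, for
$1\le\ell\le L_0$ the averages are bounded by \eqref{ul} and \eqref{struct}, and
\eqref{avg} follows after enlarging $C$. \hfill$\Box$

\section{Pointwise bounds}

\subsection{Regularity result}

\paragraph{Proof of Theorem 2.3.} We use the original variables, so $\eps=1$.
From Lemma 4.1, \eqref{sob} and \eqref{ul} we have, for a.a.\ $t$,
\begin{equation}\label{W6}
 \|\zeta_yD^2u\|+\|\zeta_yW'(u)\|_6
 \le C\bigl(1+\|\zeta_y\mu\|+\|\zeta_y\nabla\mu\|\bigr).
\end{equation}
The main task is to bound $\|\zeta_y\nabla\mu\|$ uniformly in time.

\emph{Step 1: a differential inequality.} For $0<h<1$ we put
\[
 v(t):=\frac{u(t+h)-u(t)}h,\qquad\bar\mu(t):=\frac1h\int_t^{t+h}\mu(s)\,ds .
\]
Then $\bar\mu(t)\in D(A)$ and
\[
 v=-A\bar\mu,\qquad\partial_t\bar\mu=Av+av,
\]
where $a$ is the mean value of $W''$ between $u(t)$ and $u(t+h)$. The function
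$W'(r)+C_Wr$ is monotone, and $|r|\le C(1+|W'(r)|)$. Hence (A4) gives
\[
 0\le a+C_W\le C\xi^q,\qquad\xi:=1+|W'(u(t))|+|W'(u(t+h))| .
\]
With $\zeta=\zeta_y$, we introduce
\[
 G_y:=\|\zeta\nabla\bar\mu\|^2,\quad S_y:=\|\zeta\nabla v\|^2,\quad
 N_y:=\int e^{-\sigma|x-y|}|\nabla\bar\mu|^2,\quad b_y:=\|\xi\|_{L^6(B(y))} .
\]
We have $G_y\le CN_y\le C\sup_{y'}G_{y'}$. By \eqref{ul} and \eqref{W6},
\begin{equation}\label{Nb}
 \int_t^{t+1}\bigl(N_y+b_y^2\bigr)ds\le C .
\end{equation}
Testing $v=-A\bar\mu$ by $\zeta^2v$ gives
$\|\zeta v\|^2\le2(G_yS_y)^{1/2}+CG_y$. We apply \eqref{ell} to $\bar\mu$ minus
a constant and use \eqref{poin}. It follows that
\begin{equation}\label{interp}
 \|\zeta v\|^2+\|\zeta D^2\bar\mu\|^2+\|\zeta\nabla\bar\mu\|_6^2
 \le CN_y^{1/2}(S_y+N_y)^{1/2}.
\end{equation}
The function $\varphi:=\zeta^2v+\nabla\zeta^2\cdot\nabla\bar\mu$ belongs to
$\bV$, and
\[
 \frac12G_y'=\int\zeta^2\nabla\bar\mu\cdot\nabla\partial_t\bar\mu
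 =-\int\varphi\,\partial_t\bar\mu=-\int\nabla v\cdot\nabla\varphi-\int av\varphi .
\]
The Young inequality gives
$-(a+C_W)v\varphi\le C(a+C_W)\zeta^2|\nabla\bar\mu|^2$. Estimating the other
terms by \eqref{interp}, we get
\[
 G_y'+S_y\le CN_y+C\int\zeta^2\xi^q|\nabla\bar\mu|^2 .
\]
On each ball $B=B(y')$, the H\"older inequality and \eqref{interp} yield
\[
 \int_B\xi^q|\nabla\bar\mu|^2
 \le b_{y'}^q\|\nabla\bar\mu\|_{L^2(B)}^{2-q/2}\|\nabla\bar\mu\|_{L^6(B)}^{q/2}
 \le Cb_{y'}^qN_{y'}^{1-q/8}(S_{y'}+N_{y'})^{q/8}.
\]
Therefore, summing over a maximal $1$-separated set of points $y'$,
\begin{equation}\label{diffG}
 G_y'+S_y\le CN_y
 +C\sum_{y'}e^{-2|y-y'|}\,b_{y'}^qN_{y'}^{1-q/8}(S_{y'}+N_{y'})^{q/8}.
\end{equation}

\emph{Step 2: absorption.} Let $t_1\ge0$, $0<\tau_1\le1$ and $\phi(t):=t-t_1$.
The quantity
\[
 Y:=\sup_y\Bigl\{\sup_{t_1\le t\le t_1+\tau_1}\phi G_y
 +\int_{t_1}^{t_1+\tau_1}\phi S_y\,dt\Bigr\}
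\]
is finite, because $\Omega$ is bounded and $h>0$. Moreover, $\phi N_y\le CY$. We
multiply \eqref{diffG} by $\phi$ and integrate. Then we use \eqref{Nb} and the
H\"older inequality in time, with the exponents $2/q$, $8/q$ and $8/(8-5q)$. The
result is
\[
 Y\le C+C\tau_1^{1-5q/8}\,Y .
\]
Since $q<8/5$, we can fix $\tau_1$ so that the last term is absorbed, and then
$Y\le C$. Letting $h\to0$, we obtain
\begin{equation}\label{supmu}
 \sup_y\|\zeta_y\nabla\mu(t)\|^2\le C\max\{1,1/t\}\quad\mbox{for a.a.\ }t>0 .
\end{equation}

Suppose now that $\mu_0\in\bV$ and $|\nabla\mu_0|\le M$. For $-h\le t<0$ we set
$u(t):=u_0$ and $\bar\mu(t):=h^{-1}\int_0^{t+h}\mu\,ds$. On this interval we
still have $v=-A\bar\mu$, while $\partial_t\bar\mu=Av+av+\mu_0/h$. Thus
\eqref{diffG} holds there with the additional term $Ch^{-1}G_y^{1/2}$, and
$G_y(-h)=0$. The same argument with $t_1=-h$ and $\phi=1$ gives
$Y\le C+CY^{1/2}$. In this case the factor $\max\{1,1/t\}$ can therefore be
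removed from \eqref{supmu}.

\emph{Step 3: conclusion.} In this step the constants may depend on $t_0$. By
\eqref{supmu}, \eqref{mubound}, \eqref{W6} and \eqref{ul},
\[
 \|u(t)\|_{H^2(\Omega\cap B(y))}+\|W'(u(t))\|_{L^6(B(y))}\le C
\]
for all $y$ and a.a.\ $t\ge t_0$. In particular, $u(t)$ is bounded in
$C^{0,1/2}(\overline\Omega)$. By (A1) and (A4), the function
$g:=(1+|W'|)^{1-q}$ is Lipschitz continuous, so $g(u(t))$ is bounded in
$C^{0,1/2}(\overline\Omega)$ too. With $\alpha:=6/(q-1)$, it follows that
\[
 \int_{\Omega\cap B(y)}\bigl(g(u(y,t))+C|x-y|^{1/2}\bigr)^{-\alpha}dx
 \le\int_{B(y)}\bigl(1+|W'(u(t))|\bigr)^6\le C .
\]
As $\alpha>2d$, this forces $g(u(y,t))\ge c$, that is, $|W'(u(y,t))|\le C$. The
bound extends to every $t\ge t_0$, because $u$ is continuous with values in
$\bH$. \hfill$\Box$

\subsection{Quartic and logarithmic potentials}

\paragraph{Proof of Corollaries 2.1 and 2.2.} Let $\mathcal W$ be the class of
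all $W\in C^2(\R)$ such that
\[
 \min W=0,\qquad W'(0)=0,\qquad r^2-1\le W''(r)\le3r^2 .
\]
In this class, \eqref{adm} holds with $c_0=k^2/4-1$ whenever $|k|>2$. For fixed
levels $k_+=-k_-\ge3$, all the constants listed in Subsection 2.3 can be chosen
independently of $W\in\mathcal W$. So can the constant in Theorem 2.3.

We claim that there is an absolute constant $C_*$ such that, for
$W\in\mathcal W$ and $|v_0|\le1$ in $\R^3$, the equation
\begin{equation}\label{mild}
 v(t)=e^{-t\Delta^2}v_0+\int_0^t\Delta e^{-(t-s)\Delta^2}W'\bigl(v(s)\bigr)\,ds
\end{equation}
has a unique global solution, and $|v|\le C_*$. Lower dimensions are included by
adding dummy variables.

The kernel of $D^je^{-t\Delta^2}$ has $L^1$ norm $C_jt^{-j/4}$. Hence bounded
solutions of \eqref{mild} are unique. The contraction principle gives a solution
on $[0,2t_0]$ with $|v|\le C_1$ and $|\nabla v(t_0)|\le C_1$, where $t_0>0$ and
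$C_1\ge3$ are absolute constants. Suppose first that $v_0$ has period $R\ge1$ in
each variable. On $[t_0,2t_0]$, the function $v$ is then the weak solution of
(P) on the torus with datum $v(t_0)$. Theorem 2.3, with $k_\pm=\pm C_1$ and
$M=C_1$, bounds this weak solution for $t\ge2t_0$ by an absolute constant. Being
bounded, it satisfies \eqref{mild}. This proves the claim for periodic data.

For general $v_0$, we extend its restriction to $(-R/2,R/2)^3$ periodically and
let $R\to\infty$. The corresponding solutions are bounded by $C_*$, and by
\eqref{mild} they are locally equicontinuous for $t>0$. A subsequence converges
to a solution of \eqref{mild} with the same bound. The claim is proved.

The substitution $u(x,t)=\delta\,v(\delta x/\eps,\delta^4t/\eps^2)$ transforms
\eqref{CHeps} into the same equation with $\eps=1$ and with the nonlinearity
$\delta^{-3}W'(\delta r)$. For the quartic potential we take
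$\delta:=\max\{1,\|u_0\|_{L^\infty}\}$. The new nonlinearity is
$r^3-\delta^{-2}r$, whose potential lies in $\mathcal W$. Corollary 2.1 follows.

For the logarithmic potential we define $\widetilde W$ by $\widetilde W'(0)=0$
and
\[
 \widetilde W''(r):=\frac{r^2}{1-\min\{r^2,1/4\}}-(\kappa-1).
\]
Then $\widetilde W'=W'$ on $[-1/2,1/2]$. Since $0\le\kappa-1\le\delta^2$, the
function $\delta^{-3}\widetilde W'(\delta r)$ is the derivative of an element of
$\mathcal W$. By the claim, the solution of \eqref{CHeps} with the potential
$\widetilde W$ satisfies $|u|\le C_*\delta\le1/2$. Hence it solves the
logarithmic equation, which proves (i).

For (ii), we make the same substitution, with $\eps=1$, in problem (P) for
$\widetilde W$. It replaces $R$ by $\delta R\ge1$ and $\omega$ by
$\delta\omega\le1$. The new data satisfy the assumptions of Theorem 2.3 with
$k_\pm=\pm3$, $M=1$ and $t_0=0$. Thus $|u|\le C\delta$, where $C\ge1$ depends
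only on $\Omega_0$. We take $\delta_*:=1/(2C)$. By uniqueness, $u$ is the
solution of (P) for the logarithmic potential. \hfill$\Box$

\section{Appendix}

Here $\Omega=R\,\Omega_0$ with $R\ge1$, and $\omega\in[0,1]$. All constants
depend only on $\Omega_0$. The curvatures of $\Gamma$ and their derivatives are
bounded uniformly in $R$, and $\Gamma$ has a tubular neighbourhood of a fixed
width $r_0$. Consequently, $\overline\Omega$ is covered with bounded overlap by
\emph{cells}, which are images of a ball or a half-ball under uniformly smooth
charts. The usual Sobolev and trace inequalities therefore hold with uniform
constants.

\paragraph{Lemma A.}
{\it For $y\in\overline\Omega$ and $0<\theta\le1$, there is a function
$\zeta\in C^\infty(\overline\Omega)$ satisfying \eqref{weight}.}

\paragraph{Proof.} If $\theta R\le1$, take $\zeta=1$. Let $\theta R>1$, and put
$\zeta_0(x):=\exp(-\sqrt{1+|x|^2})$. On the torus, take the sum of
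$\zeta_0(\theta(x-y-Rn))$ over $n\in\mathbb Z^d$. Otherwise, let $(x',s)$ be
normal coordinates near the boundary of $\theta\Omega$. Fix a smooth
nondecreasing function $\phi$ which vanishes near $0$ and equals $s$ for
$s\ge r_0/2$. Define $\Pi(x',s):=(x',\phi(s))$, and extend $\Pi$ as the
identity. Then $\Pi(x)-x$ and its derivatives are bounded uniformly, and
$\zeta(x):=\zeta_0(\Pi(\theta x)-\theta y)$ has the required properties.
\hfill$\Box$

\paragraph{Lemma B.}
{\it The inequalities \eqref{sob}, \eqref{ell} and \eqref{poin} hold.}

\paragraph{Proof.} It is enough to prove \eqref{sob} and \eqref{ell} for
$\zeta=1$, since the general case follows on applying them to $\zeta z$. As
$d\le3$, we have $H^1(\Omega)\subset L^6(\Omega)$ and
$W^{1,1}(\Gamma)\subset L^2(\Gamma)$, and the trace maps $H^1(\Omega)$ into
$L^4(\Gamma)$. The second embedding, applied to $|g|^3$, gives
\begin{equation}\label{GN}
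 \omega\int_\Gamma|g|^6d\Gamma
 \le C\|g\|_{L^4(\Gamma)}^4\,\omega\|g\|_{H^1(\Gamma)}^2 .
\end{equation}
The choice $g=z$ proves \eqref{sob}.

For $z\in D(A)$, Reilly's formula \cite{Rei77} reads
\[
 \int_\Omega\bigl(|\Delta z|^2-|D^2z|^2\bigr)dx
 =2\int_\Gamma\partial_\nu z\,\Delta_\Gamma z\,d\Gamma+\mathcal R,\qquad
 |\mathcal R|\le C\int_\Gamma\bigl(|\partial_\nu z|^2+|\nabla_\Gamma z|^2\bigr)d\Gamma,
\]
where $\mathcal R$ contains the curvature terms. If $\omega=0$, the mixed term
vanishes. If $\omega>0$, it is cancelled by the mixed term of
$\omega\int_\Gamma|\omega^{-1}\partial_\nu z-\Delta_\Gamma z|^2d\Gamma$. In both
cases
\[
 \int_\Omega|D^2z|^2dx+\omega\int_\Gamma|\Delta_\Gamma z|^2d\Gamma
 \le\|Az\|^2+|\mathcal R| .
\]
The trace inequality gives
$|\mathcal R|\le\frac12\int_\Omega|D^2z|^2dx+C\|\nabla z\|^2$. With the Bochner
formula on $\Gamma$, we obtain the bound for $\|D^2z\|$. The bound for
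$\|\nabla z\|_6$ follows from the embeddings above and from \eqref{GN} with
$g=|\nabla_\Gamma z|$.

Finally, let $a$ be the mean value of $z$ on a cell containing $y$. The geodesic
distance in $\overline\Omega$ is comparable to $|x-y|$, uniformly in $R$. Hence
a cell $Z$ at distance $n$ from $y$ is reached by a chain of at most $C(1+n)$
cells, in which consecutive cells overlap on a set of volume at least $c$. The
Poincar\'e and trace inequalities on the cells give
\[
 \int_Z|z-a|^2\le C(1+n)\int_{\Omega\cap\{|x-y|\le C(1+n)\}}|\nabla z|^2dx .
\]
We multiply by $e^{-n}$ and sum over the cells. This proves \eqref{poin} for
small $\sigma$. \hfill$\Box$

\paragraph{Lemma C.}
{\it If $g\in\bH$, the maximizer in \eqref{defF} belongs to $D(A)$ and satisfies
\eqref{obst}.}

\paragraph{Proof.} This is a form of the Lewy--Stampacchia inequality. Let
$\psi$ minimize, over all of $\bV$, the strictly convex functional
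\[
 \frac12\int\bigl(|\nabla\psi|^2+\lambda\psi^2\bigr)-\int g^+\psi+\int g^-\psi^+ .
\]
Replacing $\psi$ by $\psi^+$ does not increase its value. Hence $\psi\ge0$, and
$\psi$ is the maximizer in \eqref{defF}. The last term is convex and continuous
on $\bH$, so the Euler--Lagrange equation is
$A\psi+\lambda\psi=g^+-\chi g^-$, where $0\le\chi\le1$ and $\chi=1$ on
$\{\psi>0\}$. We may set $\chi=1$ on $\{g>0\}$. The right-hand side is then
$\chi g\in\bH$, and so $\psi\in D(A)$. \hfill$\Box$

\end{document}
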